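\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\osc}{osc}
\title{The rate of neck pinching in the Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the Willmore flow
\[
\partial_tf=-(\Delta H+|A^\circ|^2H)\,\nu
\]
of closed surfaces in $\R^3$ and establish a stable law for the closing of a neck. We find open sets of embedded spheres and tori of revolution, with energy arbitrarily close to $8\pi$, for which a catenoidal neck pinches at a finite time $T$ with radius asymptotic to a positive multiple of $\sqrt{T-t}\,|\log(T-t)|^{-4}$. The multiple can be read off from the surface at time $T$. The proof carries over to this fourth order problem the nonlocal inner-outer reduction that Sire, Wei and Zheng \cite{SWZ} used for the harmonic map flow with free boundary.
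\end{abstract}
\maketitle

\section{Introduction}
Let $f:\Sigma\to\R^3$ be an immersion of a closed surface with unit normal $\nu$, second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. Its Willmore energy is
\[
\W(f)=\frac14\int_\Sigma H^2\,d\mu .
\]
The Willmore flow is the associated $L^2$ gradient flow
\begin{equation}\label{flow}
\partial_tf=V\nu,\qquad V=-(\Delta H+|A^\circ|^2H),
\end{equation}
where $A^\circ$ is the trace free part of $A$. It satisfies $\frac d{dt}\W=-\frac12\int V^2d\mu$.

Kuwert and Sch\"atzle proved that the flow can be continued as long as $|A|^2d\mu$ does not concentrate \cite{KS02}, and that spheres with $\W\le8\pi$ converge to round spheres \cite{KS04}. Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS} obtained convergence under the same bound for tori of revolution. Slightly above $8\pi$ there are spheres \cite{B09} and tori \cite{DMSS} whose flows do not converge. These arguments do not tell when the singularity occurs. The computations of Mayer and Simonett \cite{MS} suggest that the time can be finite (see also \cite{BGN}), and this is listed as an open problem in \cite{DMRS,MBS}. Finite time singularities are known when area or volume terms are added to the energy \cite{MW,B18}, and Wheeler \cite{Wh} recently constructed a self-similar pinch-off for surface diffusion.

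For the two dimensional harmonic map flow much more is known. Chang, Ding and Ye \cite{CDY} proved that it can blow up. The rate $(T-t)|\log(T-t)|^{-2}$ was predicted in \cite{BHK} and proved by Rapha\"el and Schweyer \cite{RS} and by D\'avila, del Pino and Wei \cite{DPW}. Sire, Wei and Zheng \cite{SWZ} obtained it for the flow with free boundary. We address the corresponding question for \eqref{flow}: \emph{at which rate does a neck close in finite time?}

We work with surfaces of revolution about the $z$-axis and write $r$ for the distance to the axis. The relevant stationary solution is the catenoid $r=\lambda\cosh(z/\lambda)$, whose waist radius $\lambda$ is a free parameter. We prove the following.

\begin{theorem}\label{main}
Let $\Sigma$ be the sphere or the torus and let $\eps>0$. There is a nonempty set of smooth embeddings $f_0:\Sigma\to\R^3$ with $\W(f_0)<8\pi+\eps$, open in the $C^2$ topology among surfaces of revolution, with the following properties. The flow \eqref{flow} starting at $f_0$ has a finite maximal time $T$. For $t<T$ the surface contains an annulus of waist radius $\lambda(t)$ which consists, for $2\lambda(t)\le r\le10$, of two graphs $z=u_\pm(r,t)$. There is $\beta=\beta(f_0)>0$ such that
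\begin{equation}\label{rate}
\lambda(t)=64\pi^{3/2}\beta\,\frac{\sqrt{T-t}}{|\log(T-t)|^4}\,(1+o(1))\quad\text{as }t\nearrow T.
\end{equation}
After a vertical translation and a dilation by $1/\lambda(t)$, the annulus converges in $C^1_{loc}$ to the catenoid $r=\cosh z$. The functions $u_\pm(\cdot,t)$ converge locally uniformly as $t\nearrow T$, and
\begin{equation}\label{final}
u_+(r,T)-u_-(r,T)=\frac\beta2\,\frac{r^2}{|\log r|}\,(1+o(1))\quad\text{as }r\to0 .
\end{equation}
\end{theorem}

By \cite{KS04,DMSS}, the number $8\pi$ cannot be lowered. We do not claim that every neck pinch obeys \eqref{rate}, and we do not treat perturbations that break the symmetry. As far as we recall, the exponents $\frac12$ and $4$ were predicted by formal matched asymptotics in work of Vargas Rivera with van den Berg and Hulshof. We could not consult that work and use nothing from it, but the prediction should be credited to them.

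We follow the \emph{inner-outer} strategy of \cite{DPW,SWZ}. The bubble acts on the outer solution as a concentrated source, and Duhamel's formula and the dilation mode of the bubble then give an equation that is nonlocal in time. Here the force exerted by the neck plays the part of $\dot\lambda$ in \cite{SWZ}, and it decays like $|\log(T-t)|^{-2}$ for the same reason.

The new difficulty is that this force does not move the surface at leading order. The waist is determined at the next order, by a second nonlocal equation of the form $\partial_\tau^{1/2}x=\frac\pi4\log x+\cdots$, which stays nonlinear in the limit. We solve it by taking $x$ as the independent variable. In place of the global fixed point argument of \cite{SWZ} we pass from one scale to the next, in the spirit of \cite{BKL}, and this also gives stability. Apart from local well-posedness, the proof uses only one earlier result on \eqref{flow}, the lifespan theorem of \cite{KS02}.

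\section{Construction of the approximate solution}

\subsection{Surfaces of revolution}
All surfaces below have $\W\le9\pi$. The profile curve $(r,z)$ lies in $\{r>0\}$ and either is closed or ends at two poles on the axis. By uniqueness, the flow preserves the symmetry. We choose the parameter $s$ so that
\[
r'=r\cos\theta,\qquad z'=r\sin\theta,\qquad \nu=(-\sin\theta,\cos\theta).
\]
The principal curvatures are $\theta'/r$ and $\sin\theta/r$, the area element is $d\mu=2\pi r^2ds$, and the Laplacian of a symmetric function is $r^{-2}\partial_s^2$. Hence
\begin{equation}\label{ode}
\theta'+\sin\theta=rH,\qquad H''+UH=-r^2V,\qquad U:=\tfrac12(rH-2\sin\theta)^2 .
\end{equation}
Norms on arcs refer to $d\mu$ unless $ds$ is indicated. A closed profile is regarded as periodic. Its period is bounded below, since $\pi\le\int|\theta'|\,ds\le\int(1+|rH|)\,ds$.

Let $J$ be an interval of length one and $0<l<1$. Denote by $\osc_l$ the largest oscillation on a subinterval of length $l$. By the mean value theorem, every $C^1$ function $\phi$ satisfies
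\begin{equation}\label{interp}
\begin{aligned}
\sup_J|\phi'|&\le\osc_l\phi'+C_l\|\phi\|_{L^2(J,ds)},\\
\sup_J|\phi|&\le l\sup_J|\phi'|+C_l\|\phi\|_{L^2(J,ds)} .
\end{aligned}
\end{equation}
Since $\int_JU\,ds\le C$, we have $\osc_lH'\le l^{1/2}\|r^2V\|_{L^2(J,ds)}+C\sup_J|H|$. As $r$ varies on $J$ by at most a factor $e$, it follows that for every $\eta>0$
\begin{equation}\label{local}
\sup_J(|H|+|H'|)\le\eta\,r\|V\|_{L^2(J)}+C_\eta\,r^{-1}\|H\|_{L^2(J)} .
\end{equation}

We fix smooth nonincreasing functions $\chi,\zeta$ on $[0,\infty)$ such that $\chi=1$ on $[0,1]$, $\chi(y)=y^{-4}$ for $y\ge2$, $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. For a pair $\phi_\pm$ we write $\bar\phi=\frac12(\phi_++\phi_-)$.

\subsection{The shape of a neck}
A \emph{neck} is a component $\Gamma$ of the part $\{r\le10\}$ of the profile curve which contains no pole and whose \emph{waist} $\lambda=\min_\Gamma r$ is at most $4$. We orient and parametrize it so that $r(0)=\lambda$ and $\theta(0)=\pi/2$, and we put $\Gamma_\rho=\Gamma\cap\{r\le\rho\}$. On the catenoid $\theta$ equals $\theta_c$, where $\cos\theta_c=\tanh s$ and $\sin\theta_c=\sech s$.

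\begin{lemma}\label{neck}
There is $\eps_0>0$ with the following property. If $\|H\|_{L^2(\Gamma)}\le\eps_0$, then $\Gamma\cap\{r\ge2\lambda\}$ consists of two graphs $z=u_\pm(r)$ over $[2\lambda,10]$, on which $\pm\cos\theta\ge\frac34$. If $2\lambda\le\rho\le10$ and $\eps=\|H\|_{L^2(\Gamma_\rho)}$, then on $\Gamma_\rho$
\begin{equation}\label{n1}
|\theta-\theta_c|+\Big|\log\frac r{\lambda\cosh s}\Big|+\|\theta-\theta_c\|_{L^2(ds)}+\|U-2\sech^2s\|_{L^1(ds)}\le C\eps ,
\end{equation}
and for $2\lambda\le r\le\rho$
\begin{equation}\label{n2}
u_+-u_-=2\lambda\arcosh\frac r\lambda+O(\eps r),\qquad \pm r\partial_ru_\pm=\lambda+O\Big(\frac{\lambda^3}{r^2}+\eps r\Big).
\end{equation}
In particular $\mu(\Gamma_\rho)\le C\rho^2$.
\end{lemma}

\begin{proof}
A closed surface has $\int H^2d\mu\ge16\pi$, so $\Gamma$ is an arc with both ends on $r=10$. Take first $\rho=10$ and $s\ge0$; the case $s\le0$ is symmetric. The function $\phi=\theta-\theta_c$ solves $\phi'=-c\phi+rH$ with $\phi(0)=0$ and $|c-\tanh s|\le|\phi|$. As long as $|\phi|\le\frac14$, this gives
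\[
|\phi(s)|\le C\int_0^se^{-(s-\xi)/2}|rH|\,d\xi .
\]
Since $\|rH\|_{L^2(ds)}\le\eps$, we get $\|\phi\|_\infty+\|\phi\|_{L^2(ds)}\le C\eps$ on the whole arc. The bound for $U$ follows. The bound for $r$ follows from $(\log r)'=\tanh s+O(|\phi|\sech s+\phi^2)$. This proves \eqref{n1} and the graph property.

Next, $z'=r\sin\theta=\lambda+O(\eps r)$ and $\int_0^sr\,d\xi\le Cr(s)$. Together with \eqref{n1} this gives \eqref{n2}. By the graph property $\Gamma_\rho$ is an arc for every $\rho\ge2\lambda$, so the same proof applies to it.
\end{proof}

\subsection{The inner problem}
The Jacobi operator $\partial_s^2+2\sech^2s$ of the catenoid annihilates
\[
Z_0=s\tanh s-1,\qquad Z_1=\tanh s,
\]
which come from dilation and vertical translation.

\begin{lemma}\label{inner}
In the setting of Lemma \ref{neck}, assume that $S=\log(\rho/\lambda)\ge10$ and that $\eps S$ is sufficiently small. Put $a=-H(0)$, $a_1=H'(0)$, $E=H-aZ_0-a_1Z_1$ and $M=\eps/\rho+\rho\|V\|_{L^2(\Gamma_\rho)}$. Then on $\Gamma_\rho$
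\[
S|a|+|a_1|+|H|\le CM,\qquad |E|+|E'|\le Cr\|V\|_{L^2(\Gamma_\rho)}+C\eps SM .
\]
\end{lemma}

\begin{proof}
By \eqref{ode} and variation of constants,
\[
E(s)=-\int_0^sk(s,\xi)\big(r^2V+(U-2\sech^2\xi)H\big)\,d\xi,
\]
where $k=(s-\xi)\tanh s\tanh\xi+\tanh s-\tanh\xi$. We have $|k|+|\partial_sk|\le C(1+|s-\xi|)$. By \eqref{n1}, $r(\xi)\le Ce^{-|s-\xi|}r(s)$ for $\xi$ between $0$ and $s$. Hence
\[
|E|+|E'|\le Cr\|V\|_{L^2(\Gamma_\rho)}+C\eps S\sup|H| .
\]
On the two intervals $S-1\le\pm s\le S$ the radius is comparable to $\rho$. Since $Z_0$ is even and $Z_1$ is odd, taking $L^2$ norms there gives $S|a|+|a_1|\le C(\eps/\rho+\sup|E|)$. Therefore $\sup|H|\le CM+C\eps S\sup|H|$. The last term can be absorbed, and the lemma follows.
\end{proof}

\subsection{Choice of the scales}
This subsection is formal and only explains the definitions that follow. By the two lemmas, near the axis the half gap $w=\frac12(u_+-u_-)$ satisfies $w\approx\lambda\log(2r/\lambda)$ and $\Delta w\approx a\log(2r/e\lambda)$. At leading order the outer equation is therefore $w_t+\Delta^2w=2\pi a\delta_0$. Duhamel's formula for $\Delta w$, evaluated at $r\sim\lambda$, gives
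\[
\int_0^{t-\lambda^4}\frac{a(t')}{t-t'}\,dt'\approx\text{const}.
\]
If $\lambda^4$ equals $(T-t)^2$ up to logarithms, this is the equation satisfied by $\dot\lambda$ in \cite{DPW,SWZ}. It leads to $a\approx\beta\ell^{-2}$ with $\ell=\frac12|\log\lambda|$.

A constant force is balanced by a multiple of $r^2\log r$, so only the variation of $a$ moves the sheets. When $\lambda$ is multiplied by $x$, the force changes by $\omega\log x$ with $\omega=\beta\ell^{-3}$. In time $\varrho^4$ this displaces the sheets by about $\omega\varrho^2$. That amount equals their height $\lambda\ell$ when $\varrho=\ell^2\sqrt{\lambda/\beta}$.

\subsection{The ansatz}
We write radial functions on $\R^2$ as functions of the radius $y$. We put $dm=2\pi y\,dy$ and $X=L^2(\chi\,dm)$, and from now on $\Delta$ is the flat Laplacian. Let $K(y,\tau)$ be the kernel of $e^{-\tau\Delta^2}$. By Fourier inversion,
\[
2\pi K(0,\tau)=\gamma\tau^{-1/2},\qquad\gamma:=\sqrt\pi/4 .
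\]
The function $G(\cdot,\tau)=e^{-\tau\Delta^2}\log y$ satisfies $\Delta G=2\pi K$ and $\partial_\tau G=-2\pi\Delta K$. By scaling,
\[
G(0,\tau)=\tfrac14\log\tau+G(0,1),\qquad G(y,\tau)-G(0,\tau)=D(y\tau^{-1/4}).
\]
Here $D$ is smooth, $|D|\le C\log(1+y^2)$, and $|y^j\partial_y^jD|\le C_j\min(1,y^2)$ for $j\ge1$. Define
\begin{equation}\label{hstar}
\tau_*=(\gamma\pi)^{-2}=\frac{16}{\pi^3},\qquad h_*(y)=\int_0^\infty D(y\xi^{-1/4})\,\frac{d\xi}{2(\tau_*+\xi)} .
\end{equation}
Then $h_*$ is smooth for $y>0$, and $|h_*|\le C\log^2(2+y)$.

Given a neck with small waist $\lambda$ and parameters $\beta>0$, $b\in\R$, we set
\begin{equation}\label{scales}
\ell=\tfrac12|\log\lambda|,\quad\varrho=\ell^2\sqrt{\lambda/\beta},\quad\omega=\beta\ell^{-3},\quad
H_0=\frac\beta{\ell^2}\log\frac{2r}{e\lambda}+b\cos\theta ,
\end{equation}
and $\|\phi\|_\varrho^2=\varrho^{-2}\int_\Gamma\chi(r/\varrho)\phi^2d\mu$. The neck is \emph{$d$-prepared} with parameters $(\beta,b)$ if
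\begin{equation}\label{prepared}
\big\|\omega^{-1}(H-H_0)-h_*(r/\varrho)\big\|_\varrho<d .
\end{equation}
For $\beta\in[\frac12,2]$ and $|b|\le1$ we will use that $|H_0|\le C$ on $\Gamma$ and that
\begin{equation}\label{arith}
\lambda\varrho^{-2}=\omega/\ell,\qquad\log(\varrho/\lambda)=\ell+O(\log\ell),\qquad\varrho\,\ell^n\to0\ \text{ as }\lambda\to0,\text{ for each }n.
\end{equation}

\section{The inner-outer scheme}

\subsection{Local energy and continuation}
Along the flow we have $\partial_tH=\Delta_\Sigma V+|A|^2V$, $\partial_td\mu=-HV\,d\mu$ and $\partial_tr=-V\sin\theta$. For a smooth $\psi(r)$ that is constant near $0$, integration by parts gives
\begin{multline}\label{energy}
\frac d{dt}\int\psi H^2d\mu+2\int\psi V^2d\mu\\
=\int V\Big(\frac4r\psi_r\cos\theta\,H'+2\Big(\psi_{rr}\cos^2\theta+\frac{\psi_r}r\Big)H-3\psi_r\sin\theta\,H^2\Big)d\mu .
\end{multline}
Suppose that $r|\psi_r|+r^2|\psi_{rr}|\le k$ on a unit interval $J$. By \eqref{local} and $\|H\|_{L^2(J)}\le C$, the contribution of $J$ to the right hand side is at most
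\begin{equation}\label{block}
k\int_J(\eta V^2+C_\eta r^{-4}H^2)\,d\mu\qquad\text{for every }\eta>0 .
\end{equation}

We use the following result \cite[Theorem 1.2]{KS02}. There are $\eps_{KS},c>0$ such that, if a closed immersion has $\int|A|^2d\mu\le\eps_{KS}$ in every ball of radius $\rho$, then its flow exists for a time at least $c\rho^4$.

For a small constant $\eps_1$, our standing assumption on the initial surface is
\begin{equation}\label{H}
\int_\Sigma\chi(r)H^2d\mu<\eps_1^2,\quad\text{and there is exactly one neck, of waist less than }1.
\end{equation}

\begin{lemma}\label{cont}
If $\eps_1$ is small, the neck extends to a continuous family of necks $\Gamma(t)$, $0\le t<\min(T,1)$, satisfying the hypothesis of Lemma \ref{neck}. If $T\le1$, the waist $\lambda(t)$ tends to $0$ as $t\nearrow T$.
\end{lemma}

\begin{proof}
Take $\psi=\chi(r)$ in \eqref{energy} and sum \eqref{block} over unit intervals. By Gronwall's inequality, for $t<\min(T,1)$,
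\[
\int_{\{r\le10\}}H^2d\mu+\int_0^t\!\int_{\{r\le10\}}V^2d\mu\,dt\le C\eps_1^2 .
\]
Thus Lemma \ref{neck} applies to every neck. A neck meets $r=10$ transversally, so it persists forward and backward in time as long as its waist stays below $4$. Its orientation is preserved, being determined by the sign of the total change of $\theta$.

Since $|\partial_tu_\pm|\le2|V|$, the integral $\int_8^9(u_+-u_-)\,dr$ changes by $O(\eps_1)$ in total. By \eqref{n2} it equals $\Phi(\lambda)+O(\eps_1)$, where $\Phi(\lambda)=2\int_8^9\lambda\arcosh(r/\lambda)\,dr$. As $\Phi'\ge c>0$ on $(0,4]$, the waist changes by $O(\eps_1)$. Hence the initial neck persists. Moreover, any neck with waist at most $2$ can be traced back to time $0$, so it is $\Gamma(t)$.

Suppose that $T\le1$ and that $\lambda(t_n)>r_0$ for some $r_0\in(0,2)$ and $t_n\nearrow T$. At time $t_n$ the set $\{r\le r_0\}$ is then contained in at most two arcs of $\{r\le10\}$ that start at a pole. Normalize $\theta=0$ at the pole. On such an arc
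\[
\int(H^2-|A|^2)\,d\mu=4\pi\int\theta'\sin\theta\,ds\ge0,
\]
so $\int_{\{r\le r_0\}}|A|^2d\mu\le C\eps_1^2$. A ball of radius $\rho$ contains at most a fraction $C\rho/r_0$ of each circle of latitude with $r\ge r_0$, and $\int_\Sigma|A|^2d\mu\le4\W$. So the lifespan theorem applies at $t_n$ with a radius independent of $n$. This contradicts the maximality of $T$.
\end{proof}

\begin{lemma}\label{loc}
Let $0<\rho\le1$ and $I=[t_0,t_0+2\rho^4]\cap[0,\min(T,1))$. Then
\[
\sup_I\int_{\Gamma_\rho}H^2d\mu+\int_I\int_{\Gamma_\rho}V^2d\mu\,dt\le C\int_{\Gamma(t_0)}\chi(r/\rho)H^2d\mu+C\rho^4 .
\]
\end{lemma}

\begin{proof}
Use \eqref{energy} on $\Gamma$ with $\psi=\chi(r/\rho)\zeta(r/10)$. On unit intervals that meet $\{r\ge5\}$, the bound \eqref{block} holds with $k=C\rho^4$. On the others $\psi=\chi(r/\rho)$, whose derivatives vanish for $r\le\rho$. Hence
\[
\frac d{dt}\int_\Gamma\psi H^2d\mu+\int_\Gamma\psi V^2d\mu\le C\rho^{-4}\int_\Gamma\psi H^2d\mu+C\rho^4\int_\Sigma(V^2+H^2)\,d\mu .
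\]
Now apply Gronwall's inequality and $\int_0^T\!\int V^2d\mu\,dt\le2\W(f_0)$.
\end{proof}

\subsection{The outer equations and the matching conditions}
Fix a constant $C_1$. We call a time $t_0<\min(T,\frac12)$ \emph{admissible} if $\Gamma(t_0)$ is $1$-prepared with $\beta\in[\frac12,2]$ and $|b|\le1$, and if on $I=[t_0,t_0+\varrho^4]\cap[0,T)$
\begin{equation}\label{M}
\sup_I\int_{\Gamma_\rho}H^2d\mu+\int_I\int_{\Gamma_\rho}V^2d\mu\,dt\le C_1\rho^2\qquad\text{for }\varrho\le\rho\le10 .
\end{equation}
Let $t_0$ be admissible. We freeze $\ell,\varrho,\omega$ and the function $H_0(r,\theta)$ at their values for $\lambda_0=\lambda(t_0)$, and we set
\[
\tau=\frac{t-t_0}{\varrho^4},\quad y=\frac r\varrho,\quad x=\frac{\lambda(t)}{\lambda_0},\quad h=\frac{H-H_0}\omega,\quad\widetilde V=\frac{\varrho^2V}\omega,\quad\sigma=\ell^{-20}.
\]
Fix $\kappa\in(0,\frac12)$. Let $[0,\hat\tau]$ be the largest subinterval of $[0,1]$ on which $\kappa\le x\le2$. By Lemma \ref{cont} the flow is smooth on this closed interval. In the rest of this section $\tau\in[0,\hat\tau]$ and $\lambda_0\to0$. The symbols $O$ and $o$ may depend on $C_1$ and $\kappa$, while constants $C$ do not. By \eqref{M}, the function
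\[
N(\tau)=1+\varrho\|V\|_{L^2(\Gamma_\varrho)}+\sigma\varrho\|V\|_{L^2(\Gamma_{\varrho/\sigma})}
\]
satisfies $\int N^2d\tau=O(1)$.

On the annulus $\Omega=\{\sigma\le y\le1/\sigma\}$ put $w_\pm=\pm u_\pm/\varrho^2$, and let $H_\pm$ be the mean curvature of the two sheets. By \eqref{n1}, \eqref{M} and \eqref{local}, over $\Omega$ we have
\begin{equation}\label{flat}
\sup\sin^2\theta+\int(\theta'^2+\sin^2\theta)\,ds=O(\varrho^2\sigma^{-2}),\qquad|H|+|H'|=O(\sigma^{-2}N).
\end{equation}
On the sheets the following identities are exact:
\begin{gather*}
\partial_\tau w_\pm=\frac{\varrho^2V}{|\cos\theta|},\qquad\Delta w_\pm=\frac{\sin\theta}{r|\cos\theta|}+\frac{\theta'}{r|\cos\theta|^3},\\
y\partial_y\big(|\cos\theta|\,y\partial_yH_\pm\big)=-y^2\partial_\tau w_\pm-\frac{UH}{|\cos\theta|}.
\end{gather*}
By \eqref{flat}, replacing $|\cos\theta|$ by $1$ or dropping $U$ produces errors with a factor $\varrho^2$ times a power of $\ell$. In particular
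\begin{equation}\label{lap}
\|\Delta w_\pm-H_\pm\|_{L^2(\Omega,dm)}=O(\varrho).
\end{equation}
We integrate outward from $y=\sigma$. The values there are given by Lemmas \ref{neck} and \ref{inner} with $\rho=\varrho$, where $\eps=O(\varrho)$, $S=O(\ell)$ and $M=O(N)$. This yields
\begin{align}
y\partial_yw_\pm&=\frac\lambda{\varrho^2}+\int_\sigma^yH_\pm\,\xi\,d\xi+O(\sigma),&
\bar w(\sigma)&=\frac\lambda{\varrho^2}\log\frac{2\sigma\varrho}\lambda+O(\sigma),\label{m1}\\
y\partial_yH_\pm&=a-\int_\sigma^y\partial_\tau w_\pm\,\xi\,d\xi+O(\sigma N),&
\bar H(\sigma)&=a\log\frac{2\sigma\varrho}{e\lambda}+O(\sigma N).\label{m2}
\end{align}
Lemma \ref{inner} also gives $|H|=O(N)$ on $\Gamma_\varrho$. Consequently
\begin{equation}\label{core}
\int_0^{\hat\tau}\varrho^{-2}\int_{\Gamma_{\sigma\varrho}}h^2d\mu\,d\tau=O(\sigma^2\omega^{-2})=o(1).
\end{equation}

Now put $Q_\pm=\beta\ell^{-2}\log(2y\varrho/e\lambda_0)\pm b$ and
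\[
h_\pm=\frac{H_\pm-Q_\pm}\omega,\qquad v_\pm=\frac{w_\pm(\tau)-w_\pm(0)}\omega,\qquad\tilde a=\frac{a-\beta\ell^{-2}}\omega .
\]
Over $\Omega$ we have $h=h_\pm+O(\varrho)$. From \eqref{m1}, \eqref{m2} and \eqref{arith},
\begin{align}
y\partial_yv_\pm&=\frac{x-1}\ell+\int_\sigma^y\big(h_\pm(\tau)-h_\pm(0)\big)\xi\,d\xi+O(\ell^{-17}),\label{e1}\\
\bar v(\sigma)&=x-1+O(\ell^{-1}\log\ell),\label{e2}\\
y\partial_yh_\pm&=\tilde a-\int_\sigma^y\partial_\tau v_\pm\,\xi\,d\xi+O(\ell^{-17}N),\label{e3}\\
\bar h(\sigma)&=\tilde a\log\frac{2\sigma\varrho}{e\lambda}-\ell\log x+O(\ell^{-17}N).\label{e4}
\end{align}

\subsection{Estimate of the remainder}
The bound \eqref{M} controls $H$, but the motion of the neck is decided at the much smaller order $\omega$. The next lemma reaches that order.

\begin{lemma}\label{excess}
There is an absolute constant $C_2$ such that, for $\lambda_0$ small depending on $C_1$ and $\kappa$,
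\[
\sup_{[0,\hat\tau]}\|h\|_\varrho^2+\int_0^{\hat\tau}\|\widetilde V\|_\varrho^2\,d\tau\le C_2 .
\]
\end{lemma}

\begin{proof}
Let $\psi=\chi(y)\zeta(\sigma y)$ and $[\phi]^2=\varrho^{-2}\int_\Gamma\psi\phi^2d\mu$. Summing \eqref{M} over dyadic annuli in $\{y\ge1/2\sigma\}$ gives
\begin{equation}\label{tail}
\sup_\tau\big(\|h\|_\varrho^2-[h]^2\big)+\int\big(\|\widetilde V\|_\varrho^2-[\widetilde V]^2\big)d\tau=O(\sigma^2\omega^{-2})=o(1).
\end{equation}
By \eqref{flat}, the identity \eqref{energy} becomes
\[
\frac d{d\tau}[H]^2+2\omega^2[\widetilde V]^2=\sum_\pm\int_\Omega\partial_\tau w_\pm\,(4\psi_y\partial_yH_\pm+2H_\pm\Delta\psi)\,dm+O(\varrho N^2).
\]
The functions $Q_\pm$ are harmonic and independent of $\tau$, so $4\psi_y\partial_yQ_\pm+2Q_\pm\Delta\psi=2\Delta(\psi Q_\pm)$. Hence the quantity
\[
\mathcal E=[H]^2-2\sum_\pm\int_\Omega w_\pm\Delta(\psi Q_\pm)\,dm+\sum_\pm\int_\Omega\psi Q_\pm^2\,dm
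\]
satisfies
\begin{equation}\label{dE}
\omega^{-2}\frac{d\mathcal E}{d\tau}+2[\widetilde V]^2=\sum_\pm\int_\Omega\partial_\tau v_\pm\,(4\psi_y\partial_yh_\pm+2h_\pm\Delta\psi)\,dm+o(N^2).
\end{equation}
The integrand is supported in $y\ge1$. On a unit interval $J$ in the variable $\log y$, \eqref{e3} and \eqref{interp} give
\[
\sup_J|y\partial_yh_\pm|\le\eta\,y\|\partial_\tau v_\pm\|_{L^2(J,dm)}+C_\eta y^{-1}\|h_\pm\|_{L^2(J,dm)}+o(N).
\]
Since $y|\psi_y|+y^2|\Delta\psi|\le C\chi$, the right hand side of \eqref{dE} is therefore at most $\|\widetilde V\|_\varrho^2+C\|h\|_\varrho^2+o(N^2)$.

It remains to compute $\mathcal E$. Green's formula, \eqref{lap} and \eqref{m1} give
\begin{align*}
\sum_\pm\int_\Omega\big(w_\pm\Delta(\psi Q_\pm)-\psi Q_\pm H_\pm\big)dm
&=-2\pi\sum_\pm\Big(\frac\beta{\ell^2}w_\pm-Q_\pm\,y\partial_yw_\pm\Big)\Big|_{y=\sigma}+O(\varrho)\\
&=-\frac{4\pi\beta\lambda}{\ell^2\varrho^2}\Big(\log\frac{2\sigma\varrho}\lambda-\log\frac{2\sigma\varrho}{e\lambda_0}\Big)+O(\sigma)\\
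&=-4\pi\omega^2x(1-\log x)+O(\sigma).
\end{align*}
Also $\varrho^{-2}\int_{\Gamma_{\sigma\varrho}}(|HH_0|+H_0^2)\,d\mu=O(\sigma)$ by \eqref{M}. Therefore
\[
\omega^{-2}\mathcal E=[h]^2+8\pi x(1-\log x)+o(1).
\]
We have $|x(1-\log x)|\le1$ for $0<x\le2$, and $\|h(0)\|_\varrho\le C$ by \eqref{prepared}. Integrate \eqref{dE}, use \eqref{tail}, and apply Gronwall's inequality.
\end{proof}

\subsection{The reduced problem}
Given $h^0_\pm\in X$, put $g(\tau)=(\Delta e^{-\tau\Delta^2}\bar h^0)(0)$. The reduced problem is the scalar equation
\begin{equation}\label{red}
x(\tau)=1-\int_0^\tau g(\xi)\,d\xi+\gamma\int_0^\tau\frac{\log x(\xi)}{\sqrt{\tau-\xi}}\,d\xi ,
\end{equation}
together with the formula
\begin{equation}\label{redh}
h_\pm(\tau)=e^{-\tau\Delta^2}h^0_\pm+2\pi\int_0^\tau\Delta K(\cdot,\tau-\xi)\log x(\xi)\,d\xi .
\end{equation}

\begin{prop}\label{limit}
Consider a sequence of flows satisfying \eqref{H} and of admissible times, with $C_1$ and $\kappa$ fixed and $\lambda_0\to0$. Extend $h_\pm$ by zero outside $\Omega$, and $x$ as a constant after $\hat\tau$. Along a subsequence, $h_\pm(0)\rightharpoonup h^0_\pm$ in $X$, $\hat\tau\to\hat\tau_\infty$, and $x$ converges uniformly on $[0,\hat\tau_\infty]$ to a solution of \eqref{red}. For every $\tau'<\hat\tau_\infty$, the functions $h_\pm$ converge to \eqref{redh} strongly in $L^2(\{y\le1\}\times(0,\tau'))$.
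\end{prop}

\begin{proof}
The function $\widetilde N=N+\|\widetilde V\|_\varrho$ is bounded in $L^2(d\tau)$. For $y\le1$ the integral in \eqref{e3} is $O(y\widetilde N)$. Integrating \eqref{e3} and inserting \eqref{e4} gives
\[
\bar h(y)=\tilde a\log\frac{2y\varrho}{e\lambda}-\ell\log x+O(\widetilde N),\qquad\sigma\le y\le1 .
\]
Average over $\frac12\le y\le1$ and use Lemma \ref{excess}. We get $\tilde a\,(\ell+O(\log\ell))=\ell\log x+O(\widetilde N)$, and so
\begin{equation}\label{force}
\tilde a-\log x\to0\quad\text{in }L^2(d\tau).
\end{equation}
Using \eqref{e3} once more, we see that $h_\pm$ is bounded in $L^2_\tau H^1$ on compact subsets of $\{y>0\}$, and that
\begin{equation}\label{logb}
|h_\pm|=O(\widetilde N)(1+|\log y|)\qquad\text{for }\sigma\le y\le1 .
\end{equation}

By \eqref{e1} and Lemma \ref{excess}, $|\partial_yv_\pm|=O(1+1/(\ell y))$ for bounded $y$. Also $\partial_\tau v_\pm$ is bounded in $L^2_\tau X$, and $v_\pm(0)=0$. Hence a subsequence of $v_\pm$ converges locally uniformly in $\{y>0\}$, uniformly in $\tau$. The limit is Lipschitz in $y$ up to the origin. By \eqref{e2},
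\[
\bar v(y)=x-1+O(y)+o(1)\qquad\text{for }\sigma\le y\le1 .
\]
So $x$ converges uniformly, and in the limit $\bar v(0,\tau)=x(\tau)-1$.

By \eqref{e1}, at each time $h_\pm(\tau)$ converges weakly to $h^0_\pm+\Delta v_\pm(\tau)$. On a compact annulus this gives convergence in $L^2_\tau H^{-1}$. The $L^2_\tau H^1$ bound upgrades it to convergence in $L^2$, and \eqref{logb} extends this to the origin.

We keep the same letters for the limits. By \eqref{e3} and \eqref{force} we have $y\partial_yh_\pm=\log x-\int_0^y\partial_\tau v_\pm\,\xi\,d\xi$. This says that $\Delta h_\pm=2\pi\log x\;\delta_0-\partial_\tau v_\pm$ on $\R^2$. Thus
\[
\partial_\tau v_\pm+\Delta^2v_\pm=-\Delta h^0_\pm+2\pi\log x\;\delta_0,\qquad v_\pm(0)=0 .
\]
Since $v_\pm$ is continuous in $\tau$ with values in $X$, it is tempered, and Duhamel's formula applies:
\[
v_\pm(\tau)=-\int_0^\tau\Delta e^{-\xi\Delta^2}h^0_\pm\,d\xi+2\pi\int_0^\tau K(\cdot,\tau-\xi)\log x(\xi)\,d\xi .
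\]
Evaluating $\bar v$ at the origin gives \eqref{red}. Applying $\Delta$ gives \eqref{redh}.
\end{proof}

\section{Stability theory for the reduced problem}
Put $q=-\dot x$ and $p=q/x$. For absolutely continuous positive $x$ with $x(0)=1$, equation \eqref{red} is equivalent to
\begin{equation}\label{q}
q(\tau)=g(\tau)+\gamma\int_0^\tau\frac{p(\xi)}{\sqrt{\tau-\xi}}\,d\xi .
\end{equation}
Let $x_*=\sqrt{1-\tau/\tau_*}$, so that $p_*=\frac1{2(\tau_*-\tau)}$. For $h^0_\pm=h_*$, formula \eqref{hstar} and $\Delta G=2\pi K$ show that $g$ equals
\[
g_*(\tau)=\gamma\int_{-\infty}^0\frac{p_*(\xi)}{\sqrt{\tau-\xi}}\,d\xi .
\]
This function is positive and decreasing. Since
\[
\gamma\int_{-\infty}^\tau\frac{p_*(\xi)}{\sqrt{\tau-\xi}}\,d\xi=\frac{\gamma\pi}{2\sqrt{\tau_*-\tau}}=-\dot x_*,
\]
the function $x_*$ solves \eqref{q} with $g=g_*$. We show that this self-similar solution is attracting.

\begin{prop}\label{stab}
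There is $d_*\in(0,1)$ such that the following holds whenever $\sum_\pm\|h^0_\pm-h_*\|_X^2\le d_*^2$. Equation \eqref{red} has a unique positive continuous solution on a maximal interval $[0,\tau_\infty)$, and $\tau_\infty<1$. The solution is less than $\frac32$, it decreases once it is below a fixed positive level, and it tends to $0$ as $\tau\to\tau_\infty$. As $x=x(\tau)\to0$, uniformly in $h^0_\pm$,
\begin{equation}\label{s1}
\tau_\infty-\tau=(\tau_*+o(1))\,x^2 .
\end{equation}
Moreover there are numbers $c_\pm(\tau)$ with $|c_\pm|\le C\log^2x$ such that, with the same uniformity,
\begin{equation}\label{s2}
\int_{y\le x^{-1/2}}\chi(y)\big|h_\pm(\sqrt x\,y,\tau)-\log x\,\log(\sqrt x\,y)-c_\pm-h_*(y)\big|^2dm\to0 .
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1.} \emph{The solution reaches zero.} Uniqueness, and continuation while $x$ stays in a compact subset of $(0,\infty)$, are standard for Volterra equations with integrable kernel. Note that $\tau_*<0.52$. Fix $\tau_1\in(0,\tau_*)$ with $x_*(\tau_1)\le g_*(1)/20$.

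The Cauchy--Schwarz inequality gives $|g-g_*|\le Cd_*\tau^{-3/4}$ on $(0,1]$. For large $L$ and small $d_*$, the right hand side of \eqref{q} is a contraction near $q_*=-\dot x_*$ in the norm $\sup_{(0,\tau_1]}e^{-L\tau}\tau^{3/4}|q|$. Hence $|q-q_*|\le Cd_*\tau^{-3/4}$ on $(0,\tau_1]$. In particular $x<\frac32$ there, and $x_1:=x(\tau_1)$ is within a factor $2$ of $x_*(\tau_1)$.

For $\tau_1\le\tau\le1$ we write \eqref{q} as
\begin{equation}\label{q2}
q(\tau)=\alpha(\tau)+\gamma\int_{\tau_1}^\tau\frac{p(\xi)}{\sqrt{\tau-\xi}}\,d\xi,\qquad
\alpha(\tau)=\gamma\int_{-\infty}^{\tau_1}\frac{p_*(\xi)}{\sqrt{\tau-\xi}}\,d\xi+O(d_*).
\end{equation}
For small $d_*$ we have $\frac12g_*(1)\le\alpha\le C$. Then $q$ cannot have a first zero after $\tau_1$, so $q\ge\alpha$. Thus $x$ decreases and reaches $0$ at a time $\tau_\infty\le\tau_1+\frac15<1$.

{\bf Step 2.} \emph{The rate.} On $(0,x_1]$ take $x$ as the independent variable and put $n(x)=2\tau_*xq$. For $x_*$ this function equals $1$. The time needed to go from $ux$ to $x$ is $\tau_*x^2\int_1^u2\xi\,d\xi/n(x\xi)$. Since $2\gamma\sqrt{\tau_*}=2/\pi$, equation \eqref{q2} becomes
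\begin{equation}\label{hodo}
n(x)=2\tau_*\alpha x+\frac2\pi\int_1^{x_1/x}\Big(\int_1^u\frac{2\xi\,d\xi}{n(x\xi)}\Big)^{-1/2}\frac{du}u .
\end{equation}
The integral term is increasing in $n$ and homogeneous of degree $\frac12$. We can therefore argue as in Krasnosel'ski\u{\i}'s theory of concave operators. We use
\[
\frac2\pi\int_1^\infty\frac{du}{u\sqrt{u^2-1}}=1,\qquad\frac2\pi\int_1^2\frac{du}{u\sqrt{u^2-1}}=\frac23 .
\]
First, $\sup_{[x,x_1]}n\le C+(\sup_{[x,x_1]}n)^{1/2}$, so $n\le C$. Next, $n\ge c>0$ on $[x_1/2,x_1]$, and $n(x)\ge\frac23(\inf_{[x,x_1]}n)^{1/2}$ for $x\le x_1/2$. So $n\ge\min(c,\frac49)$. These bounds are uniform in $h^0_\pm$.

Let $\overline n$ be the upper limit as $x\to0$ of the supremum of $n(x)$ over all allowed $h^0_\pm$. Let $\underline n>0$ be the lower limit of the infimum. The range $u\ge R$ contributes at most $C/R$ to \eqref{hodo}. Letting $x\to0$ and then $R\to\infty$, we get $\overline n\le\overline n^{1/2}$ and $\underline n\ge\underline n^{1/2}$. Hence $n\to1$ uniformly. Integrating $d\tau=-2\tau_*x\,dx/n$ gives \eqref{s1}. It also gives
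\begin{equation}\label{p}
0<p\le\frac C{\tau_\infty-\tau}\ \text{ on }[\tau_1,\tau_\infty),\qquad p=\frac{1+o(1)}{2(\tau_\infty-\tau)}\ \text{ as }x\to0 .
\end{equation}

{\bf Step 3.} \emph{The profile.} Use $2\pi\Delta K=-\partial_\tau G$ and integrate by parts in \eqref{redh}:
\[
h_\pm(y,\tau)-\log x(\tau)\log y=(e^{-\tau\Delta^2}h^0_\pm)(y)+\int_0^\tau G(y,\tau-\xi)\,p(\xi)\,d\xi .
\]
Let $c_\pm$ be the value of the right hand side at $y=0$. By \eqref{s1} and \eqref{p}, $|c_\pm|\le C\log^2x$. Subtract $c_\pm$ and replace $y$ by $\sqrt x\,y\le1$.

The first term and the range $\xi\le\tau_1$ of the integral are smooth radial functions. They contribute $O(xy^2)$, which adds $O(x)$ to \eqref{s2}. In the remaining range substitute $\xi=\tau-x^2\xi'$ to obtain
\[
\int_0^{(\tau-\tau_1)/x^2}D(y\,\xi'^{-1/4})\;x^2p(\tau-x^2\xi')\,d\xi' .
\]
By \eqref{s1} and \eqref{p}, the factor $x^2p(\tau-x^2\xi')$ is at most $C/(1+\xi')$ and tends to $1/(2(\tau_*+\xi'))$. So this expression is bounded by $C\log^2(2+y)$ and tends to $h_*(y)$. Dominated convergence gives \eqref{s2}.
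\end{proof}

We can now remove the stopping time $\hat\tau$.

\begin{prop}\label{shadow}
In Proposition \ref{limit}, suppose that the necks are $d_*$-prepared. Then Proposition \ref{stab} applies to $h^0_\pm$. For every $\tau'<\tau_\infty$, the flows of the subsequence eventually exist on $[0,\tau']$. On this interval the convergence statements of Proposition \ref{limit}, the estimate \eqref{core} and Lemma \ref{excess} all hold.
\end{prop}

\begin{proof}
The first assertion follows from \eqref{prepared} and weak lower semicontinuity. Choose $\kappa$ smaller than the minimum on $[0,\tau']$ of the solution $x$ of \eqref{red}. Every limit in Proposition \ref{limit} coincides with this solution, by uniqueness. Hence $\hat\tau_\infty<\tau_\infty<1$, so $x(\hat\tau_\infty)\in\{\kappa,2\}$. Since $x<\frac32$, we have $x(\hat\tau_\infty)=\kappa$. Thus $\hat\tau_\infty>\tau'$.
\end{proof}

\section{Solving the inner-outer system}
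We prove Theorem \ref{main} in five steps. Steps 2--4 apply to every initial surface that satisfies \eqref{H} and whose neck
\begin{equation}\label{P}
\text{has small waist, has }|H|<1,\text{ and is $d_*$-prepared with }(\beta,b)=(1,0).
\end{equation}

{\bf Step 1.} \emph{Passing to the next scale.} We claim that there is $\vartheta\in(0,e^{-2})$, independent of $C_1$, with the following property. Let $t_0$ be admissible, let $\Gamma(t_0)$ be $d_*$-prepared, and let $\lambda_0$ be small depending on $C_1$. Then there is a time $t^\sharp\in(t_0,t_0+\varrho^4)$, $t^\sharp<T$, at which the neck is $d_*$-prepared with parameters $(\beta^\sharp,b^\sharp)$, and
\begin{equation}\label{step}
\begin{gathered}
\frac\vartheta2\le\frac{\lambda(t)}{\lambda_0}\le2\ \text{ on }[t_0,t^\sharp],\qquad\lambda(t^\sharp)\le\vartheta\lambda_0,\\
\frac\vartheta2\le\Big(\frac{\varrho^\sharp}\varrho\Big)^2\le\vartheta,\qquad|\beta^\sharp-\beta|+|b^\sharp-b|\le\ell^{-3/2}.
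\end{gathered}
\end{equation}
Here $\sharp$ marks the quantities \eqref{scales} at time $t^\sharp$.

Suppose the claim fails along a sequence with $\lambda_0\to0$, and apply Proposition \ref{shadow}. Along a further subsequence, for almost every $\tau$, the functions $h_\pm(\tau)$ converge in $L^2(\{y\le1\})$ and $\varrho^{-2}\int_{\Gamma_{\sigma\varrho}}h^2d\mu\to0$. Choose such a $\tau$ at which the limit of $x$ lies in $(\vartheta/2,\vartheta)$. Let $t^\sharp=t_0+\varrho^4\tau$, and let $c_\pm$ be as in \eqref{s2}. Put $a_0=\beta\ell^{-2}$, $\ell_1=\log(2\varrho/e\lambda_0)$ and $x=\lambda(t^\sharp)/\lambda_0$, and define
\[
a_0^\sharp=\frac{a_0\ell_1+\omega\bar c}{\ell_1-\log x},\qquad\beta^\sharp=a_0^\sharp(\ell^\sharp)^2,\qquad b^\sharp=b+\omega\,\frac{c_+-c_-}2 .
\]
Since $\ell_1=\ell+O(\log\ell)$ and $\ell^\sharp=\ell-\frac12\log x$, we have
\[
\frac{a_0^\sharp}{a_0}=1+\frac{\log x}\ell+O\Big(\frac{\log\ell}{\ell^2}\Big),\qquad
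\Big(\frac{\ell^\sharp}\ell\Big)^2=1-\frac{\log x}\ell+O(\ell^{-2}).
\]
The terms of order $1/\ell$ cancel in the product. Thus $\beta^\sharp=\beta+O(\ell^{-2}\log\ell)$, $\omega^\sharp/\omega\to1$ and $\varrho^\sharp/(\sqrt x\,\varrho)\to1$. This gives \eqref{step}. Moreover
\[
\frac{H_0^\sharp-H_0}\omega=(\log x+o(1))\log y+\bar c+\frac{c_+-c_-}2\cos\theta .
\]

We now split the square of the norm in \eqref{prepared}, at time $t^\sharp$, into three parts. The part $r\le\sigma\varrho$ tends to zero. The part $\sigma\varrho\le r\le\varrho$ tends to the sum over $\pm$ of the integrals \eqref{s2}. On $r\ge\varrho$ we have
\[
(\varrho^\sharp)^{-2}\chi(r/\varrho^\sharp)\le C\vartheta\,\varrho^{-2}\chi(r/\varrho).
\]
By Lemma \ref{excess} and the bounds on $c_\pm$ and $h_*$, this part is at most $C\vartheta(C_2+\log^4\vartheta)$. If $\vartheta$ is a small absolute constant, the total is eventually less than $d_*^2$. This contradiction proves the claim.

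{\bf Step 2.} \emph{Iteration.} Assume \eqref{H} and \eqref{P}. Starting from $t_0=0$, we construct times $t_k$ by Step 1. We write $\lambda_k,\ell_k,\varrho_k,\omega_k,\beta_k,b_k$ for the associated quantities. We must check that each $t_k$ is admissible, with one constant $C_1$.

By \eqref{step}, $\ell_j\ge\ell_0+j$. So the total change of $(\beta,b)$ is at most $C\ell_0^{-1/2}$, and the parameters stay in the allowed range. Also $[t_k,t_k+\varrho_k^4]\subset[t_j,t_j+2\varrho_j^4]$ for $j\le k$.

At time $t_j$, \eqref{prepared} gives $\int_\Gamma\chi(r/\varrho_j)H^2d\mu\le C\varrho_j^2$. Lemma \ref{loc} then gives \eqref{M} at $t_k$ for each radius $\rho=\varrho_j$ with $j\le k$. For radii between two of these, it follows with a constant $C/\vartheta$. For $\varrho_0\le\rho\le1$ we apply Lemma \ref{loc} at time $0$ and use $|H|<1$. For $\rho\ge1$ we use the energy bound. So $C_1$ can be fixed in advance, and if the initial waist is small the construction never stops.

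The times $t_k$ converge, and $|A|\ge1/\lambda_k\to\infty$ at the waist. Hence $T=\lim t_k<\infty$, with $T-t_k\le2\varrho_k^4$. The numbers $\beta_k$ converge to a limit, which we now call $\beta$, and $\beta\in[\frac12,2]$.

{\bf Step 3.} \emph{The rate.} Let $t^n\nearrow T$, say $t^n\in[t_{k_n},t_{k_n+1})$. Fix $j\ge1$ and apply Proposition \ref{shadow} at the times $t_{k_n-j}$.

For fixed $i\ge1$, \eqref{step} shows that $x\ge(\vartheta/2)^{i+j}$ up to the time $t_{k_n+i}$. The limit solution tends to zero at $\tau_\infty$. So the rescaled values of $t_{k_n+i}$, and hence those of $t^n$, eventually stay below some $\tau'<\tau_\infty$. The rescaled value of $T-t_{k_n+i}$ is at most $2\vartheta^{2(i+j)}$, and $i$ is arbitrary. Since the flows exist up to every $\tau'<\tau_\infty$, the rescaled value of $T$ tends to $\tau_\infty$.

Along a subsequence we therefore have
\[
\frac{T-t^n}{\varrho_{k_n-j}^4\,(\lambda(t^n)/\lambda_{k_n-j})^2}\longrightarrow\frac{\tau_\infty-\tau}{x(\tau)^2}
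\]
for some $\tau$ with $x(\tau)\le2\vartheta^j$. By \eqref{scales}, the denominator on the left is asymptotic to $\beta^{-2}(\frac12|\log\lambda(t^n)|)^8\lambda(t^n)^2$, which does not depend on $j$. Letting $j\to\infty$ and using \eqref{s1}, we conclude that
\[
T-t=(1+o(1))\,\tau_*\,\beta^{-2}\big(\tfrac12|\log\lambda(t)|\big)^8\lambda(t)^2 .
\]
In particular $|\log\lambda|\sim\frac12|\log(T-t)|$. Since $4^4\tau_*^{-1/2}=64\pi^{3/2}$, this is \eqref{rate}.

{\bf Step 4.} \emph{The profile of the singularity.} For $t\ge t_k$, Lemma \ref{loc} gives $\|H\|_{L^2(\Gamma_{\varrho_k})}\le C\varrho_k$. By Lemma \ref{neck}, the rescaled neck converges to the catenoid in $C^1_{loc}$. The functions $u_\pm(\cdot,t)$ are uniformly Lipschitz and $\partial_tu_\pm\in L^2$, so they converge locally uniformly as $t\nearrow T$.

At time $t_k$, in the variables of that step, $\bar H=\beta_k/\ell_k+O(\ell_k^{-2}\log\ell_k)+\omega_k\bar h$ for $\sigma\le y\le1$. By \eqref{m1},
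\[
\tfrac12(u_+-u_-)(r,t_k)=\frac{\beta_kr^2}{4\ell_k}+o\Big(\frac{\varrho_k^2}{\ell_k}\Big)\qquad\text{on }B_k=\{\varrho_{k+1}\le r\le\varrho_k\}.
\]
Let $j\ge k$. On $B_k$ we have $\chi(r/\varrho_j)\ge c(\varrho_j/\varrho_k)^4$. So Lemma \ref{excess} gives
\[
\|u_\pm(t_{j+1})-u_\pm(t_j)\|_{L^2(B_k,\,r\,dr)}\le C\omega_j\varrho_j\varrho_k^2 .
\]
The sum over $j\ge k$ is at most $C\omega_k\varrho_k^3$. By \eqref{n2}, $|\partial_ru_\pm|\le C\varrho_k$ on $B_k$ for $t\ge t_k$. Interpolating in one variable, we get
\[
|u_\pm(T)-u_\pm(t_k)|\le C\omega_k^{2/3}\varrho_k^2=o(\varrho_k^2/\ell_k)\quad\text{on }B_k .
\]
Since $\ell_k\sim|\log r|$ on $B_k$, this proves \eqref{final}.

{\bf Step 5.} \emph{The initial data.} We may assume $\eps<\pi$. We start from a smooth surface of revolution $f_*$ with $\W(f_*)<8\pi+\eps$ which is embedded except that two poles lie at the origin.

For the sphere, take two externally tangent round spheres. For the torus, invert a catenoid about its centre. The result has $\W=8\pi$, and near its double point it consists of two graphs $\pm u$ with $u\sim r^2|\log r|$. Replace $u$ by $(1-\zeta(r/\delta))u+\zeta(r/\delta)r^2$. This makes the surface smooth and changes $\W$ by $O(\delta^2\log^2\delta)$.

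After a large dilation we may assume that $\int\chi(r)H^2d\mu<\eps_1^2/2$ and that $\{r\le20\}$ consists of graphs around the poles with small second derivatives. Let $u^*_+$ and $u^*_-$ be the two graphs through the origin, with $u^*_+>u^*_-$ for $r>0$.

For small $\lambda$, define $\ell,\varrho,\omega$ by \eqref{scales} with $\beta=1$, and put
\[
\mathcal H(r)=\ell^{-2}\log\frac{2r}{e\lambda}+\omega h_*(r/\varrho),\qquad r_1=\ell^{10}\varrho .
\]
Solve $r'=r\cos\theta$, $z'=r\sin\theta$, $\theta'=-\sin\theta+r\mathcal H(r)$ with $(r,z,\theta)=(\lambda,0,\pi/2)$ at $s=0$. This gives a smooth curve, symmetric about $z=0$, with mean curvature $\mathcal H$. We have $|\mathcal H|\le C/\ell$ for $\lambda/2\le r\le r_1$. So the proof of Lemma \ref{neck} applies by continuity up to $r=r_1$, with $\|H\|_{L^2}\le Cr_1/\ell$. Its sheets $\pm\hat u$ therefore satisfy
\[
r^{-2}|\hat u|+r^{-1}|\hat u_r|+|\hat u_{rr}|=o(1)\qquad\text{on }[r_1/2,r_1]\text{ as }\lambda\to0 .
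\]
Moreover $r\sin\theta=\lambda+\int_\lambda^r\mathcal H(\xi)\,\xi\,d\xi>0$, because $\mathcal H>0$ on $[3\lambda,r_1]$. Hence $z$ is strictly increasing along the curve, and $\hat u>0$.

Remove the two discs $\{r\le r_1\}$ through the origin from $f_*$. Insert this curve for $r\le r_1/2$, and for $r_1/2\le r\le r_1$ use the graphs
\[
u_\pm=\pm\zeta(r/r_1)\,\hat u+(1-\zeta(r/r_1))\,u^*_\pm .
\]
The result $f_0$ is a smooth embedded sphere or torus. It has exactly one neck, on which $|H|<1$. As $\lambda\to0$ we have $\W(f_0)\to\W(f_*)$, and \eqref{H} holds. The function in \eqref{prepared} vanishes for $r\le r_1/2$ and is $O(\omega^{-1})$ on the rest of the neck. So its norm is $O(\omega^{-1}\ell^{-10})=o(1)$, and \eqref{P} holds for small $\lambda$.

Embeddedness, the energy bound, \eqref{H} and \eqref{P} all persist under $C^2$-small perturbations of $f_0$ among surfaces of revolution. Steps 2--4 apply to each such perturbation. This proves Theorem \ref{main}. \qed

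\begin{thebibliography}{99}
\bibitem{BGN} J. W. Barrett, H. Garcke and R. N\"urnberg, Stable approximations for axisymmetric Willmore flow for closed and open surfaces, ESAIM Math. Model. Numer. Anal. 55 (2021), 833--885.
\bibitem{BHK} J. B. van den Berg, J. Hulshof and J. R. King, Formal asymptotics of bubbling in the harmonic map heat flow, SIAM J. Appl. Math. 63 (2003).
\bibitem{B09} S. Blatt, A singular example for the Willmore flow, Analysis 29 (2009).
\bibitem{B18} S. Blatt, A note on singularities in finite time for the constrained Willmore flow, arXiv:1807.02025.
\bibitem{BKL} J. Bricmont, A. Kupiainen and G. Lin, Renormalization group and asymptotics of solutions of nonlinear parabolic equations, Comm. Pure Appl. Math. 47 (1994).
\bibitem{CDY} K.-C. Chang, W.-Y. Ding and R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, J. Differential Geom. 36 (1992).
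\bibitem{DMRS} A. Dall'Acqua, M. M\"uller, F. Rupp and M. Schlierf, Dimension reduction for Willmore flows of tori: fixed conformal class and analysis of singularities, arXiv:2502.12606.
\bibitem{DMSS} A. Dall'Acqua, M. M\"uller, R. Sch\"atzle and A. Spener, The Willmore flow of tori of revolution, Anal. PDE 17 (2024), 3079--3124.
\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).
\bibitem{KS02} E. Kuwert and R. Sch\"atzle, Gradient flow for the Willmore functional, Comm. Anal. Geom. 10 (2002), 307--339.
\bibitem{KS04} E. Kuwert and R. Sch\"atzle, Removability of point singularities of Willmore surfaces, Ann. of Math. 160 (2004), 315--357.
\bibitem{MBS} E. M\"ader-Baumdicker and J. Seidel, The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow, arXiv:2506.23359.
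\bibitem{MS} U. F. Mayer and G. Simonett, A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow, Interfaces Free Bound. 4 (2002), 89--109.
\bibitem{MW} J. McCoy and G. Wheeler, Finite time singularities for the locally constrained Willmore flow of surfaces, Comm. Anal. Geom. 24 (2016).
\bibitem{RS} P. Rapha\"el and R. Schweyer, Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow, Comm. Pure Appl. Math. 66 (2013).
\bibitem{SWZ} Y. Sire, J. Wei and Y. Zheng, Singularity formation in the harmonic map flow with free boundary, arXiv preprint, May 2019.
\bibitem{Wh} G. Wheeler, Pinchoff by surface diffusion, arXiv:2608.21882.
\end{thebibliography}
\end{document}
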